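\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{Exact thermodynamic limit of the hyperbolic\\
Calogero--Moser--Sutherland system in imaginary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
$N$ particles with $1/\sinh^2$ interaction start from one point and evolve in
imaginary time. For every coupling and every time we prove that the local
configuration in the bulk converges as $N\to\infty$, and we determine its law.
The particles are the logarithms of the zeros of an explicit random theta
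function, which is built from a single Brownian motion. The limit breaks
translation symmetry at all couplings and times. The theorem gives the complete
conductance statistics of thick disordered wires in the three chiral classes,
and the bulk limit of Brownian motion on the real, complex and quaternionic
general linear groups. A description of this limit was previously available
for free Fermions only.
\end{abstract}

\section{Introduction}

Kohler \cite{Koh} wrote the eigenfunctions of the Calogero--Moser--Sutherland
(CMS) systems as iterated integrals over interlacing variables, and interpreted
each integration as a creation operator. He hoped that this formalism would
lead to correlation functions, and he pointed out how little was known in the
hyperbolic case. The hyperbolic eigenfunctions are now well understood at fixed
particle number \cite{Opd,Sch,HR}. But they are $N(N-1)/2$--fold integrals, and
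they do not reveal how the particles are arranged on the scale of their spacing
when $N$ is large.

We answer this question for the imaginary time propagator, started with all
particles at one point. After a finite time the cloud has length of order $N$
and a density of order one. The same probability distribution describes the
transmission eigenvalues of a disordered wire with chiral symmetry
\cite{BMSA,BMF}. It also describes the singular values of Brownian motion on
$GL_N$ \cite{NRW}, which is the model for products of random matrices whose
number of factors is comparable to their size.

For free Fermions, that is for Dyson index $\beta=2$, the distribution is
determinantal. Its bulk limit was found in \cite{MBF,Joh,ABK,LWW}, and it
reappears in \cite{WW}. The spectral edge and the random entire function
attached to it are treated in \cite{Ahn,AM}, again for $\beta=2$. Much less is
known already for real matrices; see the recent account in \cite{GOE}. For
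$\beta\neq2$ we know of no earlier description of the bulk limit.

The form of the answer can be guessed from Jacobi's triple product,
\begin{equation}\label{jacobi}
\sum_{k\in\mathbb Z}e^{-ck^2/2}z^k\ \propto\
\prod_{k\ge1}\big(1+ze^{-c(k-1/2)}\big)\big(1+z^{-1}e^{-c(k-1/2)}\big).
\end{equation}
The logarithms of its zeros form a perfect crystal of spacing $c$. We show that
the interacting system is obtained by multiplying the $k$th term on the left by
$e^{W(k)}M(k)$. Here $W$ is a Brownian motion and $M$ is an explicit stationary
functional of $W$. The resulting series plays the part which the stochastic
zeta function \cite{VV} plays for the ground state of the trigonometric system.

The proof starts from Kohler's creation operator. We use it to show that the
characteristic polynomial of the $N$ particles has the law of the partition
function of classical hard rods in a random field. The long range interaction
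is thereby replaced by a contact interaction. This auxiliary step extends the
bidiagonal model of Dumitriu and Edelman \cite{DE}, and for $N=2$ it is a form
of Bougerol's identity \cite{Bou}. Its proof uses the exchange argument of
Heilmann and Lieb \cite{HL} and a flow of the Bogoyavlensky lattice \cite{Bog},
applied to the recurrence of a branched continued fraction \cite{PSZ}. The main
step is the limit of infinitely many rods. There we borrow the truncated second
moment method from the theory of Gaussian multiplicative chaos \cite{Ber,Sha}.

Sec.~\ref{result} states and discusses the result. Sec.~\ref{appl} contains
applications and Sec.~\ref{proofs} the proofs.

\section{Statement of the result}\label{result}

Let $\theta>0$. In the notation of \cite{Koh}, $\theta=\lambda+1$, and the
Dyson index is $\beta=2\theta$. The hyperbolic CMS Hamiltonian is
\[
H_N=-\sum_{i=1}^N\frac{\partial^2}{\partial x_i^2}
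+\sum_{i\ne j}\frac{\theta(\theta-1)}{4\sinh^2\frac{x_i-x_j}{2}} .
\]
Put $\rho_i=\theta(N+1-2i)/2$. The product function
$\psi_0=\prod_{i<j}|\sinh\frac{x_i-x_j}2|^\theta$ satisfies
$H_N\psi_0=-|\rho|^2\psi_0$, and
\begin{equation}\label{gen}
-\tfrac12\psi_0^{-1}(H_N+|\rho|^2)\psi_0
=\frac12\sum_i\frac{\partial^2}{\partial x_i^2}
+\frac\theta2\sum_{i\neq j}\coth\frac{x_i-x_j}{2}\,\frac{\partial}{\partial x_i}.
\end{equation}
Let $\mu_{N,t}$ be the heat kernel of (\ref{gen}) at time $t>0$, started at the
origin \cite{Sch}. It is a probability measure on $x_1\ge\dots\ge x_N$.
Throughout,
\[
c=\theta t .
\]

The limit is built from two independent ingredients. The first is a two--sided
Brownian motion $W$ with $W(0)=0$ and variance $t$ per unit length. We write
$W(f)=\int f\,dW$ and $W(S)=W(\one_S)$. The second is a Poisson process
$\zeta_1>\zeta_2>\dots$ of intensity $ce^{-cs}ds$ on $\mathbb R$, whose
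expectation we denote by $\bE$. It defines a semi--infinite pile of disjoint
unit rods,
\[
R_0=\bigcup_{j\ge1}[\zeta_j-j,\ \zeta_j-j+1],\qquad
f_0=\one_{R_0}-\one_{(-\infty,0]} .
\]
For $k\in\mathbb Z$, and $L\to\infty$ through the integers, set
\begin{align}
M(k)&=\lim_{L\to\infty}\bE\exp\int_{-L}^\infty f_0(s)
\Big(dW(k+s)+\frac t2\,ds\Big),\label{M}\\
\Theta(z)&=\sum_{k\in\mathbb Z}e^{-ck^2/2+W(k)}M(k)\,z^k .\label{Theta}
\end{align}
The integral in (\ref{M}) contains finitely many increments of $W$. The Poisson
process is averaged out, so $M$ and $\Theta$ are functions of $W$ alone.

\begin{theorem}[Thermodynamic limit]\label{main}
Let $\theta>0$ and $t>0$ be arbitrary.
\begin{enumerate}
\item The limit (\ref{M}) exists almost surely and in $L^1$, and $M(k)>0$.
Almost surely $\Theta$ is holomorphic in $\mathbb C\setminus\{0\}$, and
\begin{equation}\label{prod}
\Theta(z)=A\prod_{k\ge1}(1+ze^{\xi_k})\prod_{k\le0}(1+z^{-1}e^{-\xi_k})
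\end{equation}
with a unique $A>0$ and a unique non--increasing real sequence
$(\xi_k)_{k\in\mathbb Z}$.
\item Let $x$ have law $\mu_{N,t}$, let $n=n_N\to\infty$ with $n\le N/2$, and put
\[
b_N=c\Big(\frac N2-n\Big)+\log\frac{N-n}{n}.
\]
Then, in law for locally uniform convergence on $\mathbb C\setminus\{0\}$,
\begin{equation}\label{conv}
z^{-n}\prod_{i=1}^N\frac{1+ze^{x_i-b_N}}{1+e^{x_i-b_N}}
\ \longrightarrow\ \frac{\Theta(z)}{\Theta(1)} .
\end{equation}
\item Whenever $\min(n,N-n)\to\infty$, the sequence $(x_{n+k}-b_N)_k$ converges
to $(\xi_k)_k$ in finite dimensional distributions.
\item There is a stationary sequence $G_k$, a function of $W$, such that
\begin{equation}\label{displ}
\xi_k=-c\big(k-\tfrac12\big)+W(k)-W(k-1)+G_k-G_{k-1}.
\end{equation}
The displacements $\eta_k=\xi_k+c(k-\frac12)$ are stationary and ergodic, and
$K^{-1/2}\sum_{k=1}^K\eta_k$ tends to a centred Gaussian of variance $t$.
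\item The law of the point configuration $\Xi=\{\xi_k\}$ is invariant under
translation by $c$. The laws of $\Xi+a$, $0\le a<c$, are mutually singular.
\end{enumerate}
\end{theorem}

The proof is in Sec.~\ref{pfthm}. We first comment on the statement and collect
the tools.

\paragraph{Nature of the limit}
One law describes the whole bulk. Its position enters only through the centring
$b_N$. By part 5 the system is a crystal even for weak coupling and short
times. The variance in part 4 is that of independent particles, for every
$\theta$. The interaction contributes to (\ref{displ}) the spacing $c$ and a
telescoping term.

\paragraph{Creation operator}
Given $y\in[0,\infty)^N$, take weights $\omega_1,\dots,\omega_N$ with the
Dirichlet law of parameters $(\theta,\dots,\theta)$. Define the \emph{corner}
$y'$ of $y$ by
\[
\prod_{i=1}^{N-1}(1+zy_i')=\sum_{i=1}^N\omega_i\prod_{j\ne i}(1+zy_j).
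\]
It interlaces $y$, and its density is the normalised Dixon--Anderson kernel
$\mu_\lambda(y,y')$ of \cite{Koh}. Starting from $y^{(N)}=e^x$, take successive
corners $y^{(N-1)},\dots,y^{(1)}$. We call the numbers
$d_r=\prod_iy^{(r)}_i/\prod_iy_i^{(r-1)}$, $1\le r\le N$, the \emph{diagonal}
of $y$. The product of $N$ creation operators, divided by $\psi_0$ and
normalised at the origin, is
\[
\Phi_\kappa(x)=\E\prod_{r=1}^Nd_r^{\kappa_r},\qquad \kappa\in\mathbb C^N .
\]
We use the following published facts, where $(a)_j$ is the rising factorial.
\begin{itemize}
\item[(F1)] Let $P_\kappa$ be the Jack polynomial of parameter $1/\theta$. If
the partition $\kappa$ has fewer than $N$ parts, then
$\E P_\kappa(y')/P_\kappa(1^{N-1})=P_\kappa(y)/P_\kappa(1^N)$ \cite{OO}. Hence
$\Phi_\kappa=P_\kappa(e^x)/P_\kappa(1^N)$ for all partitions with at most $N$
parts. Up to a factor independent of $N$, $P_\kappa(1^N)$ equals
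$\prod_r(\theta(N-r+1))_{\kappa_r}$ \cite[VI.10]{Mac}.
\item[(F2)] $\Phi_\kappa$ is the Heckman--Opdam function $F_{\kappa+\rho}$. For
partitions this is (F1) and \cite{BO}. It extends to all $\kappa$ by Carlson's
theorem, since at fixed $x$ both sides are entire and bounded by
$Ce^{C|{\rm Re}\,\kappa|}$ \cite{Sch}.
\item[(F3)] For $v\in\mathbb R^N$ one has $|F_{iv}|\le1$ and
$\int F_{iv}\,d\mu_{N,t}=e^{-t(|v|^2+|\rho|^2)/2}$ \cite{Sch}. By the inversion
formula \cite{Opd}, these integrals determine a probability measure on
$x_1\ge\dots\ge x_N$.
\end{itemize}
Taking $\kappa=-\rho+iv$ gives the following criterion.
\begin{itemize}
\item[($*$)] If $x$ is random and $\log d_1,\dots,\log d_N$ are independent
Gaussians with means $t\rho_r$ and variance $t$, then $x$ has law $\mu_{N,t}$.
\end{itemize}

\paragraph{Hard rods}
Let $u_1,\dots,u_{N-1}$ be Gamma variables of shapes $\bar u_i=\theta(N-i)$ and
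unit scale, independent of each other and of $W$. On $[0,N-1]$ consider the
measure
\[
\mathfrak m(dq)=\sum_{i=0}^{N-1}\delta_i(dq)
+t\sum_{i=1}^{N-1}u_i\one_{(i-1,i)}(q)\,dq .
\]
The partition function of $n$ rods $[q_i,q_i+1]$ is
\begin{equation}\label{rods}
e_n=\int_{q_{i+1}\ge q_i+1}\ \prod_{i=1}^n
e^{W(q_i+1)-W(q_i)+c(\frac{N-1}2-q_i)}\,\mathfrak m(dq_i),\qquad e_0=1 .
\end{equation}

\begin{proposition}\label{prods}
If $x$ has law $\mu_{N,t}$, the polynomials $\prod_{i=1}^N(1+ze^{x_i})$ and
$\sum_{n=0}^Ne_nz^n$ have the same law.
\end{proposition}
This is proved in Sec.~\ref{pfprop}, without use of Theorem \ref{main}.

\section{Applications}\label{appl}

\subsection{Brownian motion on the general linear group}
Let $Y_t$ be Brownian motion on $GL_N$ over the real, complex or quaternion
numbers, started at the identity. Up to the normalisation of time and a common
drift, the logarithms of the eigenvalues of $Y_t^*Y_t$ have generator
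(\ref{gen}) with $\theta=\frac12,1,2$; see \cite{NRW} for the real case. Theorem
\ref{main} therefore gives their bulk limit. For $\theta=1$ it shows that the
determinantal process of \cite{Joh,ABK,LWW}, suitably scaled, is the zero set
of (\ref{Theta}).

\subsection{Disordered wires with chiral symmetry}
The transmission eigenvalues of a chiral wire with $N$ channels are
$T_i=\cosh^{-2}(x_i/2)$, and the conductance is $g=\sum_iT_i$. In the
Fokker--Planck description of \cite{BMSA,BMF}, the $x_i$ evolve with
(\ref{gen}). The classes BDI, AIII and CII have $\theta=\frac12,1,2$, and $t$ is
proportional to the length divided by $N$. Thus $N\to\infty$ at fixed $t$ is
the thick wire limit, and varying $t$ covers the crossover from metal to
insulator. The equation in \cite{BMF} has a further parameter. It only rescales
the variance $t/N$ of the centre of mass, and so does not affect the limit.

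For real $\delta$ define a random probability distribution on $\mathbb Z$ by
\[
\pi_\delta(k)\ \propto\ e^{-c(k-\delta)^2/2+W(k)}M(k),
\]
and let $g_\delta$ be four times its variance.

\begin{proposition}
Let $N\to\infty$ through even numbers and put $\delta=0$, or through odd
numbers and put $\delta=\frac12$. Then, jointly in law and uniformly in real
$\phi$,
\[
g\longrightarrow g_\delta,\qquad
\prod_{i=1}^N\Big(1-T_i\sin^2\frac\phi2\Big)\longrightarrow
\Big|\sum_k\pi_\delta(k)e^{ik\phi}\Big|^2 .
\]
Moreover $\int_0^1\E g_\delta\,d\delta=4/c$ for all $\theta$ and $t$.
\end{proposition}

\paragraph{Proof}
Put $Q(z)=\prod_i(1+ze^{x_i})$. Then $g=4(z\partial_z)^2\log Q$ at $z=1$, and
the product on the left equals $|Q(e^{i\phi})/Q(1)|^2$. Apply (\ref{conv}) with
$n=\lfloor N/2\rfloor$, for which $b_N\to c\delta$. This gives both limits. By
(\ref{prod}), $g_\delta=\sum_k\cosh^{-2}\frac12(\xi_k+c\delta)$. As the
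$\eta_k$ are identically distributed, the sum over $k$ and the integral over
$\delta$ combine to $c^{-1}\int_{\mathbb R}\cosh^{-2}(x/2)\,dx=4/c$.
\hfill$\Box$

\medskip
The product generates the counting statistics of the transmitted charge. The
dependence on the parity of $N$, discovered in \cite{BMSA}, is the shift
$\delta$. By part 5 of Theorem \ref{main}, the limit laws of the configuration
$\{x_i\}$ for even and for odd $N$ are mutually singular at every length.

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{main}}\label{pfthm}

\paragraph{1.) The rods as a death process.}
The offsets $q_i-(i-1)$ in (\ref{rods}) are non--decreasing and lie in
$[0,N-n]$. We read them as the times at which $n$ individuals die, in the
following process. Each individual dies at rate $c$. In addition there is a
round of removals at each integer time $\ell=0,\dots,N-n$. Put $r=N-n-\ell$.
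While $J>0$ individuals are alive, one of them is removed with probability
$J/(r+J)$, and the round ends at the first failure. For $r=0$ all are removed.

Attach the number $\binom{r+J}{J}$ to the state $J$ during the round at time
$\ell$, and $\binom{r+J-1}{J}$ to the state $J$ in $(\ell,\ell+1)$. The
probabilities $J/(r+J)$ and $r/(r+J)$ of removal and of failure equal the new
number divided by the old one. The rate $cJ$ of a death in $(\ell,\ell+1)$ is
this ratio times $c(r+J-1)$. The corresponding rod has index $i=n-J+1$ and
starts in the cell $(i+\ell-1,i+\ell)$, and $c(r+J-1)=t\bar u_{i+\ell}$. The
waiting times contribute $\exp(-c\sum_i(q_i-i+1))$. The ratios telescope to
$1/\binom Nn$. Comparison with (\ref{rods}) gives
\begin{equation}\label{annealed}
e_n=\binom Nn e^{cn(N-n)/2}\ \bE\big[D\,e^{W(R)}\big].
\end{equation}
Here $\bE$ averages over the death process and $R$ is the union of the rods.
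The factor $D$ is the product of $\hat u_i=u_i/\bar u_i$ over the cells
$(i-1,i)$ in which a rod starts. At most one rod starts in each cell, so
$\E D=1$.

\paragraph{2.) Centring.}
Let $n$ be as in part 2 and put $\tau=c^{-1}\log n$. We use (\ref{annealed})
with $n+k$ rods, and move the origin to the point $n+\tau$. After this shift we
may take the same $W$ for all $N$. If the death times in decreasing order are
$\tau+\zeta_j$, the rods are
\[
[k-j+\zeta_j,\ k-j+1+\zeta_j],\qquad 1\le j\le n+k .
\]
Define
\begin{gather*}
R^+=R\cap(0,\infty),\qquad V=[-n-\tau,0]\setminus R,\qquad f=\one_{R^+}-\one_V,\\
h=e^{t|R^+|-tk/2},\qquad \cE(f)=e^{W(f)-t\|f\|^2/2}.
\end{gather*}
Since $\|f\|^2=\tau-k+2|R^+|$, we have
$e^{W(R)}=e^{W([-n-\tau,0])+t\tau/2}\,h\,\cE(f)$. The first factor depends
neither on the rods nor on $k$. Put $D_0=\prod_{i\le n}\hat u_i$. By
Proposition \ref{prods}, the left side of (\ref{conv}) has the law of
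$\Theta_N(z)/\Theta_N(1)$, where
\begin{equation}\label{ThetaN}
\Theta_N(z)=\sum_{k=-n}^{N-n}\sigma_{N,k}\,e^{-ck^2/2}Z_{N,k}\,z^k,\qquad
Z_{N,k}=\bE\Big[\frac D{D_0}\,h\,\cE(f)\Big].
\end{equation}
The numbers $\sigma_{N,k}=\binom N{n+k}\binom Nn^{-1}\big(\frac n{N-n}\big)^k$
lie in $[0,1]$ and tend to $1$ for fixed $k$. We shall prove that
$Z_{N,k}\to e^{W(k)}M(k)$ in probability.

\paragraph{3.) A good event.}
Give every individual an exponential lifetime of rate $c$, and choose the
removed individuals uniformly among the living. Let $J(s)$ be the number alive
after time $s$, and $J^0(s)\ge J(s)$ the number of lifetimes exceeding $s$. At
most $\max(k,J^0(\tau))$ rods meet $(0,\infty)$, and $J^0(\tau)$ is binomial
with parameters $n+k$ and $1/n$. Hence, for all $N$ and $k$,
\begin{equation}\label{hbound}
\bE h^2\le e^{C_0(1+|k|)},\qquad C_0=C_0(t).
\end{equation}

From now until the end of step 5, $k$ is fixed and $N$ is large. Constants may
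depend on $\theta,t,k$. Put $\nu_\ell=ne^{-c\ell}$. With probability tending to
one, nobody is alive at time $N/8$. In a round at time $\ell\le N/8$ we have
$r\ge N/4$, and the mean number of removals from a state $J$ is at most $J/r$.
Therefore, for $\ell\le N/8$,
\begin{equation}\label{removals}
\bE\,\#\{\text{removals at }\ell\}\le\frac{8\nu_\ell}N,\qquad
\bE\big[J^0(\ell)-J(\ell)\big]\le\frac{8(\ell+1)\nu_\ell}N .
\end{equation}
The second bound follows from the first by the lack of memory of the lifetimes.

For $B\ge1$ let $\cG$ be the event that
\begin{itemize}
\item there are at most $B$ removals,
\item $J(\ell)\le B\nu_\ell$ for all integers $\ell\ge0$,
\item $J(\ell)\ge\nu_\ell/4$ for all integers $\ell\geq0$ with $\nu_\ell\ge B$.
\end{itemize}
For the first condition use (\ref{removals}). For the second use Doob's
inequality for the martingale $J^0(\ell)/\nu_\ell$. For the third, Chebyshev's
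inequality gives $\bP(J^0(\ell)<\nu_\ell/2)\le C/\nu_\ell$. Also, by
(\ref{removals}), the probability that $J^0(\ell)-J(\ell)>\nu_\ell/4$ for some
$\ell\le\tau$ is $O(\log^2N/N)$. Altogether
$\limsup_N\bP(\cG^c)\le C/B$, and with (\ref{hbound})
\begin{equation}\label{bad}
\limsup_N\bE[h\one_{\cG^c}]\le CB^{-1/2}.
\end{equation}
On $\cG$ the quantities $|R^+|$, $h$ and $\zeta_1$ are bounded above by a
constant $C_B$.

We can now discard $D$. On $\cG$, at least $n+k-B$ cells contribute to $D$, and
all have index at most $n+\tau+C_B$. So $D/D_0$ is a product of at most
$C_B\log N$ factors $\hat u_i^{\pm1}$ with $i\le2N/3$. By Chernoff's bound, with
probability tending to one, all these $\hat u_i$ satisfy
$|\log\hat u_i|\le N^{-1/3}$. Thus $D/D_0\to1$ uniformly on $\cG$. The
complement of $\cG$ is controlled by (\ref{bad}), because $\E[D\cE(f)]=1$ and
because $\log D_0$ has bounded mean and variance. Hence
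\begin{equation}\label{noD}
Z_{N,k}-\tilde Z_N\to0\ \text{ in probability},\qquad
\tilde Z_N=\bE[h\,\cE(f)].
\end{equation}

\paragraph{4.) Overlap of two piles.}
The length of $V$ diverges like $\tau$. The point of the proof is that two
independent copies of $V$ hardly overlap. Denote the second copy by primes, and
put $O=|V\cap V'|$ and $O^L=|V\cap V'\cap(-\infty,-L]|$. We claim that for
every $p>0$ and $L>C_B$
\begin{equation}\label{overlap}
\bE[\one_\cG\one_{\cG'}e^{pO}]\le C_{B,p},\qquad
\bE[\one_\cG\one_{\cG'}O^L]\le C_BL^{-1/2}.
\end{equation}

The piecewise translation
\[
v(s)=k-J(s)+s-\tau,\qquad s\ge0,
\]
parametrises the complement of $R$ in $[-n-\tau,\infty)$ by length. Let
$\ell^*$ be the least integer with $\nu_{\ell^*+1}<B$. On $\cG$ we have
$v(s)\ge-C_B$ for $s\ge\ell^*$. These times contribute at most $C_B$ to $O$,
and nothing to $O^L$. For $0\le\ell<\ell^*$, the times in $(\ell,\ell+1)$
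contribute on $\cG$ exactly
\[
O_\ell=\one_{\{J(\ell)\ge\nu_\ell/4\}}\,
\big|\{s\in(\ell,\ell+1):\ v(s)\in V',\
\nu_{\ell+1}/4\le J(s)\le B\nu_\ell\}\big|\ \le\ 1 .
\]

Fix the second copy in $\cG'$, and a time $s\in(\ell,\ell+1)$. If
$v(s)=v'(s-d)$, then $d$ is an integer and $J(s)=J'(s-d)+d$. For $d\ge1$ this
gives $J(s)\ge\nu_{\ell-d+1}/4$. For $d\le-1$ it gives
$J(s)\le B\nu_{\ell+|d|}$. In both cases the restriction on $J(s)$ in $O_\ell$
forces $e^{c(|d|-1)}\le4B$. So at most $C_B$ values of $J(s)$ contribute.

Given the history up to time $\ell$, $J(s)$ is binomial with parameters
$J(\ell)$ and $e^{-c(s-\ell)}$. If $J(\ell)\ge\nu_\ell/4$, each of its values
has probability at most $C(\nu_\ell(s-\ell))^{-1/2}$. Integration over $s$
yields
\[
\bE[O_\ell\mid\text{history up to }\ell]\le C_B\nu_\ell^{-1/2}.
\]
Since $e^{pO_\ell}\le1+e^pO_\ell$, successive conditioning bounds
$\bE\exp(p\sum_\ell O_\ell)$ by
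$\prod_{\ell<\ell^*}(1+e^pC_B\nu_\ell^{-1/2})$. This is bounded in $N$, because
the $\nu_\ell\ge1$ form a geometric sequence. Finally, on $\cG$ we have
$v(s)\ge-C_B\nu_\ell$ for $s\in(\ell,\ell+1)$, $\ell<\ell^*$. So only the
$\ell$ with $\nu_\ell\ge L/C_B$ contribute to $O^L$. This proves
(\ref{overlap}).

\paragraph{5.) Convergence of the coefficients.}
Put $f^L=f\one_{(-L,\infty)}$ and $\tilde Z_N^L=\bE[h\,\cE(f^L)]$. Let $Y$ and
$Y^L$ be $\tilde Z_N$ and $\tilde Z_N^L$ with the factor $\one_\cG$ inserted.
We have $\E[\cE(f)\cE(f')]=e^{t\langle f,f'\rangle}$, where
$\langle f,f'\rangle=|R^+\cap R'^+|+O$, and
$\langle f,f'\rangle-\langle f^L,f'^L\rangle=O^L$. By (\ref{overlap}) and the
Cauchy--Schwarz inequality,
\begin{align*}
\E(Y-Y^L)^2&=\bE\big[\one_\cG\one_{\cG'}hh'
\big(e^{t\langle f,f'\rangle}-e^{t\langle f^L,f'^L\rangle}\big)\big]\\
&\le C_B\,\bE[\one_\cG\one_{\cG'}e^{tO}O^L]\ \le\ C_BL^{-1/4}.
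\end{align*}
Together with (\ref{bad}), letting $B\to\infty$ last, we obtain
\begin{equation}\label{cut}
\lim_{L\to\infty}\limsup_{N\to\infty}\E|\tilde Z_N-\tilde Z_N^L|=0 .
\end{equation}

For fixed $L$, $h\,\cE(f^L)$ depends only on the points $\zeta_j>-S$, where
$S=L+|k|$. By (\ref{removals}), the probability that some individual with
lifetime above $\tau-S$ is removed tends to zero. The lifetimes above $\tau-S$,
shifted by $-\tau$, converge in total variation to the Poisson process of
Sec.~\ref{result} on $(-S,\infty)$. With (\ref{hbound}) and $\E\,\cE(f^L)=1$ it
follows that $\tilde Z_N^L\to Z^L$ in $L^1$, where $Z^L$ is the same expression
for the rods $R_0+k$.

Write $M^L(k)$ for the expectation in (\ref{M}). From
$h\,\cE(f^L)=\exp\big(W(f^L)+\frac t2\int f^L-\frac{tk}2\big)$ we get, for
$L>|k|$,
\[
Z^L=e^{W(k)}M^{L+k}(k).
\]
By (\ref{cut}), $Z^L$ is a Cauchy sequence in $L^1$. It is also a positive
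martingale in $L$, so it converges almost surely. The case $k=0$ and the
stationarity of the increments of $W$ show that (\ref{M}) exists as claimed.
By (\ref{noD}) and (\ref{cut}), $Z_{N,k}\to e^{W(k)}M(k)$ in probability.

It remains to see that $M(0)>0$. Its mean is
$\bE e^{t|R_0\cap(0,\infty)|}>0$. Expand the white noise $dW$ in the Haar basis.
Since $|f_0|\le1$, a change of finitely many coefficients multiplies all
$M^L(0)$ by factors which are bounded above and below uniformly in $L$. So
$\{M(0)=0\}$ is a tail event of independent variables, and it has probability
zero.

\paragraph{6.) Parts 1, 2 and 3.}
The sequence $M(k)$ is stationary and integrable. Hence $M(k)=O(k^2)$ almost
surely, and $W(k)=o(|k|)$. So (\ref{Theta}) converges for $z\neq0$, and
$\log|\Theta(z)|\le C(1+\log^2|z|)$ with a random $C$. By (\ref{hbound}),
$\E[D_0Z_{N,k}]\le e^{C_0(1+|k|)}$ for all $N$ and $k$, and $1/D_0$ is tight.
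The factor $e^{-ck^2/2}$ therefore makes the tails of (\ref{ThetaN}) uniformly
small. Thus $\Theta_N\to\Theta$ in probability, locally uniformly. This proves
part 2.

All zeros of $\Theta_N$ are negative, so the same holds for $\Theta$ by
Hurwitz's theorem. By the growth bound and Hadamard's theorem, $\Theta$ is a
monomial times the canonical products of genus zero, in $z$ and in $1/z$, over
its zeros. All Laurent coefficients are positive, so both products are
infinite. Exactly one labelling of the zeros makes the monomial constant. This
proves part 1.

The winding number of $\Theta$ on a zero--free circle $|z|=e^{-a}$ is the $k$
with $\xi_k>a>\xi_{k+1}$. That of the left side of (\ref{conv}) is the $k$ with
$x_{n+k}-b_N>a>x_{n+k+1}-b_N$. This gives part 3 for $n\le N/2$. The measure
$\mu_{N,t}$ is invariant under $x_i\mapsto-x_{N+1-i}$. Taking $n=N/2$ shows
that $(\xi_k)$ and $(-\xi_{1-k})$ have the same law. The same reflection then
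gives part 3 for $n>N/2$.

\paragraph{7.) Parts 4 and 5.}
Let $TW=W(1+\cdot)-W(1)$. From (\ref{Theta}),
\[
\Theta_W(e^cz)=e^{c/2+W(1)}\,z\,\Theta_{TW}(z).
\]
Insert (\ref{prod}) on both sides and use its uniqueness. This gives
\[
\xi_k(TW)=\xi_{k+1}(W)+c,\qquad A(W)\,e^{\xi_1(W)+c}=e^{c/2+W(1)}A(TW).
\]
So $\eta_k(W)=\eta_1(T^{k-1}W)$, and (\ref{displ}) holds with
$G_k=\log A(T^kW)$. The shift $T$ is ergodic, and
$\sum_{k=1}^K\eta_k=W(K)+G_K-G_0$. Part 4 and the periodicity in part 5 follow.

For the last assertion we recover the phase from the configuration, as in
\cite{AGL}. Choose $K_l\ge l$ with $\mathbb P(|G_0|>K_l/l)\le2^{-l}$. By the
Borel--Cantelli lemma, almost surely
$K_l^{-1}\sum_{k=1}^{K_l}\eta_{j+k}\to0$ for every $j\in\mathbb Z$. List the
negative points of $\Xi+a$ as $p_1\ge p_2\ge\dots$. Then $p_k=\xi_{j+k}+a$ for
some random $j$, and
\[
\frac1{K_l}\sum_{k=1}^{K_l}\Big(p_k+c\big(k-\tfrac12\big)\Big)
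\longrightarrow a-cj .
\]
Hence a fixed measurable function of the configuration $\Xi+a$ equals $a$
modulo $c$ almost surely. \hfill$\Box$

\subsection{Proof of Proposition \ref{prods}}\label{pfprop}

We treat rods on a lattice first. Fix $m\ge1$ and
$a_1,\dots,a_m>\theta(N-1)$. Put $a_0=\theta N$ and $a_{j+m+1}=a_j-\theta$. The
sites are $0,\dots,K$ with $K=N(m+1)-1$, so that $a_{K+1}=0$. Site $j$ carries
a Gamma variable $\gamma_j$ of shape $a_j$, and these are independent. A rod at
$k$ covers the sites $k,\dots,k+m$ and has weight $z\alpha_k$, where
$\alpha_k=\gamma_{k+1}\cdots\gamma_{k+m}$. Let $Q_k(z)$ be the partition
function of disjoint rods in $\{k,\dots,K\}$. Then
\[
Q_k=Q_{k+1}+z\alpha_kQ_{k+m+1}\quad(k\le K-m),\qquad Q_k=1\quad(k>K-m).
\]
The degree of $Q_0$ is $N$, and that of $Q_1,\dots,Q_{m+1}$ is $N-1$.

\begin{lemma}\label{dir}
Let $0\le k\le m$ and $n=\deg Q_k$. Then $Q_k=\prod_{i=1}^n(1+zy_i)$ with
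almost surely distinct $y_i>0$, and
\[
\frac{Q_{k+1}(z)}{Q_k(z)}=\omega_0+\sum_{i=1}^n\frac{\omega_i}{1+zy_i}.
\]
The weights are independent of $y$ and have the Dirichlet law of parameters
$(a_k-n\theta,\theta,\dots,\theta)$. For $k=0$ this means $\omega_0=0$.
\end{lemma}

\paragraph{Proof}
We may assume $n\ge1$. Renumber the sites so that $k=0$. Of the shapes we use
only $a_{j+m+1}=a_j-\theta$ and $a_{K+1}=0$.

\emph{Exchange of chains.} Superimpose a rod configuration $\cC$ of fugacity
$z$ and a configuration $\cC'$ of fugacity $z'$, and ignore common rods. Each
remaining rod overlaps at most one other rod on its left and one on its right.
So these rods form chains which alternate between $\cC$ and $\cC'$. Exchanging
the two owners along a chain preserves the weight if the chain has an even
number of rods. Otherwise it multiplies the weight by $(z'/z)^{\pm1}$.

Consider the pairs in which $\cC$ has a rod at $0$ and $\cC'$ has not. Let $X$
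and $Y$ be the total weights of those in which the chain of this rod is even
and odd. Counting before and after the exchange of this chain gives
\[
X+Y=(Q_0-Q_1)(z)\,Q_1(z'),\qquad X+\frac{z'}zY=Q_1(z)\,(Q_0-Q_1)(z').
\]
Hence
\begin{equation}\label{CD}
\frac Yz=\frac{Q_0(z)Q_1(z')-Q_1(z)Q_0(z')}{z-z'} .
\end{equation}
An odd chain of $2l+1$ rods with last site $e$ contributes to $Y/z$ a positive
multiple of $(zz')^lQ_{e+1}(z)Q_{e+1}(z')$. So for $z'=\bar z$ we have
$Y/z\ge\alpha_0|Q_{m+1}(z)|^2$. By induction on the number of sites, $Q_0$ has
only real zeros, and they are negative. Its discriminant is a non--zero
polynomial in the $\gamma_j$. Indeed, if we set $\gamma_j=0$ for
$j\equiv0 \pmod{m+1}$ and for $j\ge n(m+1)$, then
$Q_0=\prod_{i<n}(1+z\alpha_{i(m+1)})$. So the $y_i$ are almost surely distinct,
and we can write
\[
U(z):=\gamma_0\frac{Q_1(z)}{Q_0(z)}=w_0+\sum_{i=1}^n\frac{w_i}{1+zy_i}.
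\]
By (\ref{CD}) at real $z'=z$, we have $w_1,\dots,w_n\ge0$.

\emph{An isospectral flow.} Fix $z>0$. Let $\chi_j$ indicate a rod at $j$ in
the Gibbs measure with partition function $Q_0(z)$. Let $r_j$ be its mean, and
$r_j=0$ if no such rod exists. Put $p_i=zy_i/(1+zy_i)$ and
\[
\cX=\sum_{j=0}^Kv_j\,\gamma_j\frac\partial{\partial\gamma_j},\qquad
v_j=r_j-r_{j-m-1}.
\]
Then $\cX\log\alpha_k=\sum_{d=1}^m(r_{k+d}-r_{k-d})$. So $Q_0(z)\,\cX Q_0(z')$
is the weighted sum, over all pairs $(\cC,\cC')$, of a signed number of
overlaps. An overlap counts $+1$ if the rod of $\cC$ is on the right, and $-1$
if it is on the left. Odd chains count zero. Even chains count $\pm1$, and they
cancel under exchange. Hence $\cX Q_0(z')=0$. For $Q_1(z')$ only the chain of a
rod at $0$ cannot be exchanged, so $Q_0(z)\,\cX Q_1(z')=-X$. With
$v_0=r_0=1-Q_1(z)/Q_0(z)$ and (\ref{CD}) we find
\[
\cX U(z')=\frac{\gamma_0Y}{Q_0(z)Q_0(z')}=\frac z{z-z'}\big(U(z')-U(z)\big)
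=\sum_{i=1}^n\frac{p_iw_i}{1+z'y_i}.
\]
Therefore
\begin{equation}\label{flow}
\cX y_i=0,\qquad\cX w_0=0,\qquad\cX w_i=p_iw_i\quad(1\le i\le n).
\end{equation}

\emph{Its divergence.} We need three identities,
\begin{equation}\label{three}
\sum_j\gamma_j\frac{\partial v_j}{\partial\gamma_j}=0,\qquad
\sum_ja_jv_j=\theta\sum_ip_i,\qquad\sum_j\gamma_jv_j=\sum_ip_iw_i .
\end{equation}
The first sum equals
$\sum_k\sum_{d=1}^m{\rm Cov}(\chi_{k+d}-\chi_{k-d},\chi_k)=0$. The second
equals $\sum_kr_k(a_k-a_{k+m+1})=\theta\sum_kr_k$, and
$\sum_kr_k=z\partial_z\log Q_0=\sum_ip_i$. In the third, the term $j=0$ is
$\gamma_0r_0=U(0)-U(z)=\sum_ip_iw_i$. To see that the other terms cancel, let
$S_k$ be the partition function of the sites below $k$. Then
$Q_0r_k=z\alpha_kS_kQ_{k+m+1}$, and
\begin{multline*}
\frac{Q_0}z\sum_{k=1}^{K-m}(\gamma_kr_k-\gamma_{k+m}r_{k-1})\\
=\sum_{k=1}^{K-m}\gamma_k\cdots\gamma_{k+m}
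\big[(S_k-S_{k-1})Q_{k+m+1}-S_{k-1}(Q_{k+m}-Q_{k+m+1})\big].
\end{multline*}
By the recurrences for $S$ and $Q$, each of the two terms in the bracket sums
to $z\sum_{l=1}^{K-2m}\gamma_l\cdots\gamma_{l+2m}S_{l-1}Q_{l+2m+1}$.

\emph{Integration by parts.} Let $\varphi(y,w)$ be smooth, with compact support
in $\{y_1>\dots>y_n>0\}\times\mathbb R^{n+1}$. In the variables $\log\gamma_j$
the field $\cX$ is bounded with bounded derivatives, and $\cX\varphi$ is
bounded. We integrate by parts against
$\prod_j\gamma_j^{a_j}e^{-\gamma_j}\,d\log\gamma_j$. By (\ref{flow}) and
(\ref{three}),
\[
\E\sum_{i=1}^np_i\Big(w_i\frac{\partial\varphi}{\partial w_i}
+(\theta-w_i)\varphi\Big)=0 .
\]
For $n$ distinct values of $z$ the $p_i$ form an invertible Cauchy matrix,
which depends only on $y$. Multiplying $\varphi$ by the entries of its inverse
shows that the identity holds for each $i$ separately, without the factor
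$p_i$. This identity characterises the Gamma law of shape $\theta$, as one sees
by testing with $e^{-sw_i}$. So $w_1,\dots,w_n$ are independent Gamma variables
of shape $\theta$, independent of $(y,w_0)$. Finally
$w_0+\dots+w_n=\gamma_0$ has shape $a_0$ and is independent of $y$. Hence,
given $y$, $w_0$ is a Gamma variable of shape $a_0-n\theta$. Division by
$\gamma_0$ proves the lemma. \hfill$\Box$

\begin{lemma}\label{diag}
Write $Q_0=\prod_{i=1}^N(1+zy_i)$. The diagonal entries $d_1,\dots,d_N$ of $y$
are independent. Each $d_r$ is distributed as a product of $m$ independent
Gamma variables of shapes $a_j-(r-1)\theta$, $1\le j\le m$.
\end{lemma}

\paragraph{Proof}
The case $N=1$ is clear. Let $N\ge2$. By Lemma \ref{dir}, $Q_1$ describes the
corner of $y$. So $(d_1,\dots,d_{N-1})$ has the law of the diagonal belonging
to $Q_1$.

Let $1\le j\le m$, and let $y$ and $\tilde y$ now denote the $n=N-1$ variables
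of $Q_j$ and of $Q_{j+1}$. For a partition $\kappa$ with at most $n$ parts,
\[
\E[P_\kappa(\tilde y)\mid y]=P_\kappa(y)\prod_{r=1}^n
\frac{(a_j-r\theta)_{\kappa_r}}{(a_j-(r-1)\theta)_{\kappa_r}} .
\]
Indeed, by Lemma \ref{dir} the left side is a Dirichlet moment, rational in
$a_j$. When $a_j/\theta$ is an integer greater than $n$, the formula is (F1) in
$a_j/\theta$ variables, of which all but $n$ vanish. Given $y$, the formula
provides all joint moments of the bounded variables
$\tilde d_1\cdots\tilde d_r$. Hence the step from $Q_j$ to $Q_{j+1}$ multiplies
the diagonal, in law, by independent Beta variables of parameters
$(a_j-r\theta,\theta)$, $1\le r\le n$.

After $m$ steps we reach $Q_{m+1}$. This is the original model with $N-1$ and
$a_j-\theta$ in place of $N$ and $a_j$, so its diagonal is known by induction.
A Gamma variable of shape $a-r\theta$ is the product of a Beta variable of
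parameters $(a-r\theta,\theta)$ and an independent Gamma variable of shape
$a-(r-1)\theta$. The Mellin transforms of the Beta variables do not vanish on
the imaginary axis, and we can divide by them. This proves the claim for
$(d_1,\dots,d_{N-1})$.

The product $d_1\cdots d_N$ is the leading coefficient of $Q_0$, which is the
product of all $\gamma_j$ with $j\not\equiv0\pmod{m+1}$. Weighting the measure
by its $s$th power, $s\ge0$, replaces $a_1,\dots,a_m$ by $a_1+s,\dots,a_m+s$.
Hence, for imaginary $\kappa_1,\dots,\kappa_{N-1}$ and $\kappa_N=0$,
\[
\E\prod_{r=1}^Nd_r^{\kappa_r+s}=\prod_{r=1}^N\prod_{j=1}^m
\frac{\Gamma(a_j-(r-1)\theta+\kappa_r+s)}{\Gamma(a_j-(r-1)\theta)} .
\]
Analytic continuation to imaginary $s$ completes the proof. \hfill$\Box$

\paragraph{Continuum limit}
Keep $N$ fixed. Put $\Lambda=m/t$ and
$a_1=\dots=a_m=\Lambda+\frac12+\rho_1$, and let $m\to\infty$. The variables
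$\gamma_{i(m+1)}$, $1\le i<N$, are the $u_i$. The other $m$ variables of the
$r$th block of sites have shape $\Lambda+\frac12+\rho_r$. For these,
$\log(\gamma_j/\Lambda)$ has mean $\rho_r/\Lambda+O(\Lambda^{-2})$ and variance
$1/\Lambda+O(\Lambda^{-2})$. Place site $j$ at $q=j/(m+1)$. By Donsker's
theorem, the partial sums of these logarithms converge uniformly in law to $W$
plus a drift, which equals $t\rho_r$ on $(r-1,r)$. The integral of this drift
over $[q,q+1]$ is $c(\frac{N-1}2-q)$.

Divide each rod weight by $\Lambda^m$. A rod at an integer $q$ then carries $m$
factors $\gamma_j/\Lambda$. A rod at one of the $m$ sites in $(i-1,i)$ carries
$m-1$ such factors and the factor $u_i/\Lambda=tu_i/m$. The coefficients of
$Q_0(z/\Lambda^m)$ are thus Riemann sums, and they converge jointly in law to
(\ref{rods}). Since $e_N>0$, the zeros converge as well. So
$\sum_ne_nz^n=\prod_i(1+ze^{x_i})$ with real $x_i$. The diagonal depends
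continuously on the zeros and on the Dirichlet weights. By Lemma \ref{diag} and
the central limit theorem, the $\log d_r$ belonging to $e^x$ are independent
Gaussians with means $t\rho_r$ and variance $t$. Criterion ($*$) shows that $x$
has law $\mu_{N,t}$. \hfill$\Box$

\section{Conclusions}

For all couplings and times, the bulk of the hyperbolic CMS propagator from a
point converges to the zero set of the random theta function (\ref{Theta}).
This determines the joint law of all particle positions in the thermodynamic
limit, and with it the transport statistics of thick chiral wires. The creation
operator enters only through the characterisation ($*$) of the heat kernel. No
$N$--particle eigenfunction has to be evaluated.

The result is an exact probabilistic representation. It does not give the
$n$--point functions in closed form. It concerns one time and one initial
state, and it does not determine the correlations of the ground state or of
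thermal states at finite density. Wires in the Wigner--Dyson classes lead to a
CMS system of type $BC$, and we do not know a hard rod model for them.

\end{document}
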